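\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}
\newcommand{\bE}{\mathbb E}\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bW}{\mathbb W}
\newcommand{\sS}{\mathsf S}\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\MA}{MA}\DeclareMathOperator{\Ent}{Ent}
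\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\law}{law}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\title{Determinantal diffusions and controlled Monge--Amp\`ere gradient flows: a full large deviation principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Berman's probabilistic construction of K\"ahler--Einstein metrics has a dynamical version, proposed by Berman and \"Onnheim, in which Brownian particles on a polarized manifold repel each other through a Slater determinant. We prove a full large deviation principle for the trajectory of their empirical measure, on every polarized manifold, in every dimension and at every positive temperature. The rate function is the least quadratic cost of steering a drift-diffusion equation coupled to the complex Monge--Amp\`ere equation, namely the Wasserstein gradient flow of a twisted K-energy. The upper bound rests on the identification of the force acting on one particle, for arbitrary symmetric laws with bounded Fisher information per particle. The lower bound holds for all paths of finite cost. It combines the Evolution Variational Inequality for the heat flow with a time change that absorbs a logarithmic loss in the Monge--Amp\`ere estimates.
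\end{abstract}

\tableofcontents

\section{Introduction}

Let $L$ be a positive line bundle with curvature form $\omega$ over a compact complex manifold $X$ of dimension $n$. For $k$ large, set $N=\dim H^0(X,kL)$ and let $D_k(x_1,\dots,x_N)=\det(s_i(x_j))$ be the Slater determinant of a basis of $H^0(X,kL)$. On projective space this is the multivariate Vandermonde determinant. This article is about the particle system
\begin{equation}\label{eq:sde}
\dd x_i=\frac{\beta}{k}\nabla_i\log\|D_k(x_1,\dots,x_N)\|^2\,\dd t+\sqrt2\,\dd B_i,\qquad i=1,\dots,N,
\end{equation}
at inverse temperature $\beta>0$. We show that the probability that its empirical measure follows a given curve $(\mu_t)_{t\in[0,T]}$ decays exponentially in $N$. Up to a contribution of the initial law, the exponent is the value of the control problem
\begin{equation}\label{eq:control}
\begin{split}
\inf_u\ &\frac14\int_0^T\!\!\int_X|u_t|^2\,\dd\mu_t\,\dd t\\
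&\text{s.t.}\quad\partial_t\mu_t=\Delta\mu_t-\dv\big(\mu_t(\beta\nabla\varphi_t+u_t)\big),\qquad\frac{(\omega+dd^c\varphi_t)^n}{\int_X\omega^n}=\mu_t .
\end{split}
\end{equation}
For $u=0$ the constraint is, formally, the Wasserstein gradient flow of the free energy $\cF=\Ent+\beta E$, where $E$ is the pluricomplex energy.

\paragraph{Determinantal diffusions and K\"ahler--Einstein metrics}
The reversible measure of \eqref{eq:sde} has density proportional to $\|D_k\|^{2\beta/k}$. Berman \cite{Ber17} proved that these measures satisfy a large deviation principle (LDP) with rate function $\cF-\inf\cF$. Suppose that $L=K_X$, that $\beta=1$, and that the metric on $K_X$ is induced by the reference volume form. Then $\cF$ is Mabuchi's K-energy and its minimizer is the K\"ahler--Einstein volume form. The dynamics was proposed by Berman and \"Onnheim \cite[Section 4.3]{BO18}, who conjectured its macroscopic limit; see also \cite[Section 7]{Ber19}. They proved propagation of chaos for a real, toric analogue whose interaction energy is convex and Lipschitz, and left the complex setting open.

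\paragraph{Literature review}
Dynamical large deviations for mean-field diffusions go back to Dawson and G\"artner \cite{DG87}. Their relation with gradient flows and optimal control is developed in \cite{FK06,ADPZ11}. Singular interactions are treated in \cite{GZ02} for Dyson Brownian motion, in \cite{HHMT20} under integrability conditions on the kernel, in \cite{CG22} for planar vortices, and in \cite{HC23} for Riesz-type kernels. In these works the force is built from interactions among a bounded number of particles. This structure is lost in \eqref{eq:sde} as soon as $n\ge2$. The energy then couples all the particles at once, it is not semiconvex, and it blows up on a hypersurface much larger than the collision set. We know of no published dynamical large deviation bound, or mean-field limit, for \eqref{eq:sde} with $n\geq2$.

\paragraph{Our contribution}
Theorem \ref{thm:main} gives matching upper and lower bounds, with no restriction on $(X,L)$, on $\beta>0$ or on the regularity of the path. The general scheme is that of \cite{DG87,KOV89}: exponential martingales, tilting, and density of smooth paths. Two of its steps need new arguments.

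The first is to identify the force on a particle. This force is the gradient of $k^{-1}\log\|s\|^2$, where $s$ is the section vanishing at all the other particles. We show that the pairs formed by the particles and these potentials are asymptotically cyclically monotone, because moving finitely many particles produces the principal minors of a single matrix. Rockafellar's construction \cite{Ro66} then gives a common potential, for which the configuration is asymptotically Fekete. A variational argument in the spirit of \cite{BBW11} shows that this potential solves the Monge--Amp\`ere equation.

The second is the density of smooth paths. We control the drift in \eqref{eq:control} by the Fisher information only up to a logarithm, so plain mollification does not suffice. We modify the path only where its Fisher information is large, by running the heat flow for a variable time. This device comes from the study of the Schr\"odinger problem \cite{BM20,MTV23}. We then cross the modified part at the optimal speed, which absorbs the logarithm.

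We do not treat $\beta<0$, the regime relevant to Fano manifolds. Nor do we study the regularity of solutions of the limit equation, which the LDP does not require.

\paragraph{Organization}
Section \ref{sec:setting} fixes the framework and states the results. Section \ref{sec:prelim} contains estimates for the limit equation and for the particles. The upper and lower bounds are proved in Sections \ref{sec:upper} and \ref{sec:lower}. Two lemmas on cycles are deferred to Appendix \ref{sec:app}.

\section{Setting, assumptions and main results}\label{sec:setting}

\textbf{Frequently used notation}. The space $\cP(X)$ of probability measures carries the Wasserstein distance $W_2$, and $C([0,T];\cP(X))$ carries the uniform distance. The density of $\mu$ with respect to the reference measure $m$ is denoted by $\rho$, and integrals with no measure indicated are taken against $m$. We write $\cH(\cdot|\cdot)$ for relative entropy. For a probability density $f$ on $X^r$ we set $\Ent(f)=\int f\log f$ and $\cI(f)=4\int|\nabla\sqrt f|^2$. Both functionals are convex and lower semicontinuous, with value $+\infty$ where they are not defined. Constants $C$ may change from line to line and never depend on $k$.

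\subsection{Setting and assumptions}

\begin{assumption}\label{ass}
\begin{enumerate}[(a)]
\item $X$ is a compact connected complex manifold of dimension $n\ge1$. The line bundle $L\to X$ has a smooth Hermitian metric whose curvature form $\omega$ is K\"ahler. We normalize so that $k\omega+dd^c\log\|s\|^2$ is the current of integration on the divisor of $s\in H^0(X,kL)$.
\item $g$ is a K\"ahler metric on $X$, with gradient $\nabla$, Laplace--Beltrami operator $\Delta$ and normalized volume $m$.
\item $\beta>0$, $T>0$, $\beta_0\ge0$ and $U\in C(X)$ are fixed.
\end{enumerate}
\end{assumption}

By Yau's theorem \cite{Yau78}, every smooth positive normalized volume form arises as such an $m$. Since $g$ is K\"ahler, there is a smooth function $\theta>0$ such that $\Delta\varphi+\theta$ is a fixed positive multiple of the trace of $\omega_\varphi:=\omega+dd^c\varphi$. In particular $\Delta\varphi\ge-\theta$ for every $\omega$-plurisubharmonic ($\omega$-psh) function $\varphi$. With $V=\int_X\omega^n$, set
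\[
\MA(\varphi)=\frac{\omega_\varphi^n}{V},\qquad
\cE(\varphi)=\frac1{(n+1)V}\sum_{j=0}^n\int_X\varphi\,\omega_\varphi^j\wedge\omega^{n-j},\qquad
E(\mu)=\sup_\varphi\Big\{\cE(\varphi)-\int\varphi\,\dd\mu\Big\},
\]
where the supremum runs over smooth $\omega$-psh functions. The functional $\cE$ is increasing, satisfies $\cE(\varphi+c)=\cE(\varphi)+c$, and extends to all $\omega$-psh functions by decreasing limits. We put $\cF=\Ent+\beta E$ and
\[
\Phi_k=\frac1k\log\|D_k\|^2,
\]
where the basis of $H^0(X,kL)$ is scaled so that $\max\Phi_k=0$.

We use the following results from pluripotential theory. The book \cite{GZ17} is a general reference, also for the comparison and domination principles.

\begin{enumerate}[(P1)]
\item Let $\cK_r$ be the set of functions on $X^r$ that have maximum $0$ and are psh with respect to the sum of the pull-backs of $\omega$, and let $\cK=\cK_1$. Then $\cK_r$ is compact in $L^1$, and $\sup_{F\in\cK_r}\int e^{-\alpha_rF}<\infty$ for some $\alpha_r>0$. By Hartogs' lemma, for continuous $u$ the map $F\mapsto\max_A(F-u)$ is upper semicontinuous if $A$ is compact, and continuous if $A=X^r$. Every $\omega$-psh function is a decreasing limit of smooth ones.
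\item \cite{Ko98,Ko03} If $\rho\in L^q$ with $q>1$, there is a unique continuous $\varphi_\mu\in\cK$ with $\MA(\varphi_\mu)=\mu$. On bounded subsets of $L^q$, the map $\rho\mapsto\varphi_\mu$ is bounded and continuous from $L^1$ to $C(X)$. If $\rho$ is smooth and positive, then $\varphi_\mu$ is smooth and $\omega_{\varphi_\mu}$ is K\"ahler \cite{Yau78}. In that case $\nabla\varphi_\mu$ depends smoothly on parameters, by the implicit function theorem.
\item \cite{BBGZ13} For $\mu$ as in (P2), the $\omega$-psh functions with $\cE(\varphi)-\int\varphi\,\dd\mu\geq E(\mu)$ are exactly $\varphi_\mu+c$, $c\in\mathbb R$. Moreover, $E$ is finite and continuous on each sublevel set of $\Ent$ \cite[Theorem 2.17]{BBEGZ19}.
\item \cite[Theorem A and Corollary A]{BB10} Let $\cL_k(u)=N^{-1}\max_{y\in X^N}\{\Phi_k(y)-\sum_ju(y_j)\}$. For smooth $\omega$-psh functions $u,v$ one has $\cL_k(u)-\cL_k(v)\to\cE(v)-\cE(u)$.
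\end{enumerate}

The heat semigroup $\sS_s=e^{s\Delta}$ is the gradient flow of $\Ent$ in the sense of the Evolution Variational Inequality, and the squared slope of $\Ent$ is $\cI$ \cite{Er10}. Hence, by \cite[Theorem 3.5]{MS20}, there are $s_0,C>0$ such that, for $0<s\le s_0$,
\begin{equation}\label{eq:evi}
\begin{gathered}
W_2(\sS_s\mu,\sS_s\nu)\le CW_2(\mu,\nu),\qquad W_2(\sS_s\mu,\mu)\le Cs\sqrt{\cI(\mu)},\\
\cI(\sS_s\mu)\le C\big(\cI(\nu)+s^{-2}W_2^2(\mu,\nu)\big).
\end{gathered}
\end{equation}
We also have $W_2(\sS_s\mu,\mu)\le C\sqrt s$. For $\psi\in\cK$ the measure $\Delta\psi$ has bounded total variation, so the gradient bound for the heat kernel gives
\begin{equation}\label{eq:w11}
\|\sS_s\psi-\psi\|_{W^{1,1}}\le C\sqrt s .
\end{equation}
On vector fields, $\sS_s$ denotes the Hodge heat semigroup. It commutes with $\nabla$ and $\dv$, and satisfies $|\sS_sY|\le e^{Cs}\sS_s|Y|$. Finally, the Sobolev inequality on $X^r$ gives
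\begin{equation}\label{eq:sob}
\|f\|_{L^{p_r}}\le C_r(1+\cI(f)),\qquad p_r=1+\frac1{nr}.
\end{equation}
In particular, $\varphi_\mu$ is defined whenever $\cI(\mu)<\infty$. On sublevel sets of $\cI$, weak convergence implies convergence of $\sqrt\rho$ in $L^2$ and convergence of $\Ent$.

\subsection{The particle system}

We start \eqref{eq:sde} from the probability measure
\[
\pi_k\propto\exp\Big(\beta_0\Phi_k-\sum_iU(x_i)\Big)\,m^{\otimes N}.
\]
The choice $\beta_0=0$ gives independent particles, and the choice $\beta_0=\beta$, $U=0$ gives equilibrium. By \cite{Ber17} (Sanov's theorem if $\beta_0=0$) and Varadhan's lemma, the empirical measure under $\pi_k$ satisfies an LDP with speed $N$ and rate function
\[
J_0(\mu)=\Ent(\mu)+\beta_0E(\mu)+\int U\,\dd\mu-c_0,
\]
where $c_0$ is chosen so that $\min J_0=0$. We check in Section \ref{sec:particles} that \eqref{eq:sde} is well posed. We denote its law on $[0,T]$ by $\bP_k$ and set $\hat\mu^k_t=N^{-1}\sum_i\delta_{x_i(t)}$.

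\subsection{The candidate rate function}

\begin{definition}\label{def:rate}
A path $\mu\in C([0,T];\cP(X))$ is \emph{admissible} if
\[
\int_0^T\Big(\cI(\mu_t)+\int|\nabla\varphi_{\mu_t}|^2\,\dd\mu_t\Big)\dd t<\infty .
\]
For such a path we let $J(\mu)$ be the infimum of $\frac14\int_0^T\!\int|u_t|^2\,\dd\mu_t\dd t$ over the Borel vector fields $u$ for which
\begin{equation}\label{eq:pde}
\partial_t\mu_t=\Delta\mu_t-\dv\big(\mu_t(\beta\nabla\varphi_{\mu_t}+u_t)\big)
\end{equation}
holds in the sense of distributions. For all other paths $J(\mu)=+\infty$. We set $\cJ(\mu)=J_0(\mu_0)+J(\mu)$. A path is \emph{smooth} if its density is smooth and positive on $[0,T]\times X$.
\end{definition}

For admissible $\mu$ and $h\in C^\infty([0,T]\times X)$, let
\[
\ell_\mu(h)=\int h_T\,\dd\mu_T-\int h_0\,\dd\mu_0-\int_0^T\!\!\int\big(\partial_th+\Delta h+\beta\nabla\varphi_{\mu_t}\cdot\nabla h\big)\dd\mu_t\dd t .
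\]
Equation \eqref{eq:pde} says that $\ell_\mu(h)=\iint u\cdot\nabla h\,\dd\mu_t\dd t$ for all $h$. By the Riesz representation theorem, the infimum defining $J$ is attained when it is finite, and
\begin{equation}\label{eq:dual}
J(\mu)=\sup_h\Big\{\ell_\mu(h)-\int_0^T\!\!\int|\nabla h|^2\,\dd\mu_t\dd t\Big\}.
\end{equation}

\subsection{Main results}

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass}, the function $\cJ$ has compact sublevel sets in $C([0,T];\cP(X))$, and for every Borel set $A$ of paths
\[
-\inf_{A^\circ}\cJ\le\liminf_{k\to\infty}\frac1N\log\bP_k(\hat\mu^k\in A)\le\limsup_{k\to\infty}\frac1N\log\bP_k(\hat\mu^k\in A)\le-\inf_{\bar A}\cJ .
\]
\end{theorem}

The proof occupies Sections \ref{sec:upper} and \ref{sec:lower}. The first consequence identifies $J$ with De Giorgi's energy-dissipation functional for $\cF$.

\begin{corollary}\label{cor:dg}
If $J(\mu)<\infty$ and $\Ent(\mu_0)<\infty$, then $\mu$ is absolutely continuous for $W_2$, with metric speed $|\dot\mu_t|\in L^2(0,T)$, and
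\[
J(\mu)=\frac{\cF(\mu_T)-\cF(\mu_0)}2+\frac14\int_0^T\Big(|\dot\mu_t|^2+\int|\nabla\log\rho_t-\beta\nabla\varphi_{\mu_t}|^2\dd\mu_t\Big)\dd t .
\]
\end{corollary}

The second is an exponential form of the mean-field limit.

\begin{corollary}\label{cor:lln}
Suppose that the smooth path $\bar\mu$ solves \eqref{eq:pde} with $u=0$, and that the particles are initially independent with law $\bar\mu_0$. For every $\delta>0$ there is $c>0$ such that $\bP_k\big(\sup_tW_2(\hat\mu^k_t,\bar\mu_t)\ge\delta\big)\le e^{-cN}$ for large $k$.
\end{corollary}

\section{Preliminary results}\label{sec:prelim}

We estimate the Monge--Amp\`ere drift in Section \ref{sec:drift}, prove a uniqueness result in Section \ref{sec:uniq}, and turn to the particles in Section \ref{sec:particles}.

\subsection{Estimates on the drift}\label{sec:drift}

\begin{lemma}\label{lem:drift}
If $\cI(\mu)<\infty$, then
\begin{enumerate}[(a)]
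\item $\|\varphi_\mu\|_\infty\le C\log(2+\cI(\mu))$;
\item $\int|\nabla\varphi_\mu|^2\dd\mu\le C(1+\cI(\mu))\log^2(2+\cI(\mu))$.
\end{enumerate}
Moreover,
\begin{enumerate}[(c)]
\item the map $\mu\mapsto\sqrt\rho\,\nabla\varphi_\mu\in L^2$ is continuous on each sublevel set of $\cI$.
\end{enumerate}
\end{lemma}

\begin{proof}
\underline{Proof of (a).} We use a subsolution argument familiar in pluripotential theory; compare \cite{GL23}. Write $\varphi=\varphi_\mu$ and fix $q\in(1,p_1)$. By (P1), H\"older's inequality and \eqref{eq:sob}, there is $a>0$, independent of $\mu$, such that $f=\rho e^{-a\varphi}$ satisfies $1\le\|f\|_q\le C(1+\cI(\mu))$.

Let $\chi\in\cK$ solve $\MA(\chi)=c\,(1+f/\|f\|_q)\,m$, where $c\in[\frac12,1]$ normalizes the mass. By (P2), $\chi\ge-C$. The function $\chi'=\chi-a^{-1}\log(2\|f\|_q)$ satisfies $\MA(\chi')\ge e^{a\chi'}fm$, whereas $\MA(\varphi)=e^{a\varphi}fm$. The comparison principle gives
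\[
\int_{\{\varphi<\chi'\}}e^{a\chi'}f\le\int_{\{\varphi<\chi'\}}e^{a\varphi}f .
\]
Thus $\MA(\varphi)$ does not charge $\{\varphi<\chi'\}$, and $\varphi\ge\chi'$ by the domination principle.

\step{Proof of (b).} Let $A=\max\theta$ and $M\ge1$. Suppose that $|\varphi|,|\chi|\le M$ and $\Delta\varphi,\Delta\chi\ge-A$. We claim that
\begin{equation}\label{eq:hardy}
\|\xi\nabla(\varphi-\chi)\|_2^2\le CM\|\varphi-\chi\|_\infty\|\xi\|_{H^1}^2\qquad\text{for all }\xi\in H^1(X).
\end{equation}
The hypotheses are preserved by $\sS_s$, so by Fatou's lemma we may assume that all the functions are smooth. Testing $\Delta\varphi\ge-A$ with $\xi^2(\varphi+M)$ gives
\[
\|\xi\nabla\varphi\|_2^2\le2MA\|\xi\|_2^2+4M\|\nabla\xi\|_2\|\xi\nabla\varphi\|_2,
\]
whence $\|\xi\nabla\varphi\|_2\le CM\|\xi\|_{H^1}$. Consequently
\[
\int\xi^2|\Delta\varphi|\le\int\xi^2(\Delta\varphi+2A)\le CM\|\xi\|^2_{H^1}.
\]
The same bounds hold for $\chi$. With $w=\varphi-\chi$, an integration by parts yields
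\[
\|\xi\nabla w\|_2^2\le\|w\|_\infty\Big(\int\xi^2|\Delta w|+2\|\nabla\xi\|_2\|\xi\nabla w\|_2\Big),
\]
and \eqref{eq:hardy} follows. To obtain (b), take $\chi=0$ and $\xi=\sqrt\rho$, and use (a).

\step{Proof of (c).} Let $\mu_j\to\mu$ with $\cI(\mu_j)$ bounded. Then $\sqrt{\rho_j}\to\sqrt\rho$ in $L^2$, and $\varphi_{\mu_j}\to\varphi_\mu$ uniformly by (P2). Apply \eqref{eq:hardy} twice with $\chi=\sS_s\varphi_\mu$, whose gradient is bounded, to get
\[
\limsup_j\|\sqrt{\rho_j}\nabla\varphi_{\mu_j}-\sqrt\rho\nabla\varphi_\mu\|_2\le C\|\sS_s\varphi_\mu-\varphi_\mu\|_\infty^{1/2}.
\]
The right-hand side vanishes as $s\to0$, because $\varphi_\mu$ is continuous.
\end{proof}

We also need the following standard property of mollification, in which $0/0=0$.

\begin{lemma}\label{lem:moll}
Let $\rho\geq0$ be a locally integrable function and $Y$ a vector field on $\mathbb R\times X$, with $|Y|^2/\rho$ locally integrable. Let $R_\eps$ be either $\sS_\eps$, or $\sS_\eps$ composed with a standard mollifier in time. Then $R_\eps Y/\sqrt{R_\eps\rho}\to Y/\sqrt\rho$ in $L^2_{\rm loc}$.
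\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, $|R_\eps Y|^2/R_\eps\rho\le e^{C\eps}R_\eps(|Y|^2/\rho)$. The right-hand side converges to $|Y|^2/\rho$ in $L^1_{\rm loc}$. This gives uniform integrability, and also convergence in measure on $\{\rho=0\}$. Convergence in measure on $\{\rho>0\}$ is clear. We conclude by Vitali's theorem.
\end{proof}

\subsection{Weak--strong uniqueness}\label{sec:uniq}

\begin{proposition}\label{prop:uniq}
Let $h$ be smooth. Suppose that a smooth path $\bar\mu$ and an admissible path $\mu$ both solve \eqref{eq:pde} with $u=2\nabla h$, and that $\mu_0=\bar\mu_0$. Then $\mu=\bar\mu$.
\end{proposition}

\begin{proof}
\underline{The density is bounded.} Set $\phi=\beta\varphi_{\mu_t}+2h$ and choose $A>0$ such that $\Delta\phi\ge-A$. We have $\partial_t\rho+\dv j=0$ with $j=\rho\nabla\phi-\nabla\rho$. By admissibility, $j/\sqrt\rho$ and $\nabla\rho/\sqrt\rho$ belong to $L^2([0,T]\times X)$.

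Let $G\in C^2([0,\infty))$ be convex, zero on $[0,\max\rho_0]$ and positive beyond, with $G''$ compactly supported. Put $\Pi(z)=zG'(z)-G(z)\ge0$ and $\sigma=e^{-At}\rho$. We differentiate $\int G(e^{-At}\sS_s\rho_t)$ in time and let $s\to0$, using Lemma \ref{lem:moll} and the boundedness of $zG''(z)$. For almost every $t_1$ this gives
\[
\begin{split}
\int G(\sigma_{t_1})&=\int_0^{t_1}\!\!\int\Big(-A\sigma G'(\sigma)+e^{-At}\sigma G''(\sigma)\frac{\nabla\rho\cdot j}{\rho}\Big)\\
&\le\int_0^{t_1}\!\!\int\big(-A\sigma G'(\sigma)+\nabla\Pi(\sigma)\cdot\nabla\phi\big).
\end{split}
\]
For almost every $t$, both $\Pi(\sigma_t)$ and $\phi_t$ belong to $H^1$, the latter by \eqref{eq:hardy}. Hence $\int\nabla\Pi(\sigma)\cdot\nabla\phi\le A\int\Pi(\sigma)$, and the right-hand side above is at most $-A\iint G(\sigma)\le0$. Therefore $\rho\le e^{AT}\max\rho_0$.

\step{An $L^2$ estimate.} Write $\varphi=\varphi_{\mu_t}$, $\bar\varphi=\varphi_{\bar\mu_t}$, $w=\varphi-\bar\varphi$ and $\eta=\rho-\bar\rho$. Integration by parts for bounded $\omega$-psh functions gives
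\[
-\int w\eta=\frac1V\sum_{l=0}^{n-1}\int dw\wedge d^cw\wedge\omega_\varphi^l\wedge\omega_{\bar\varphi}^{n-1-l}\ge c\|\nabla w\|_2^2 .
\]
Here we kept only the term $l=0$, and used that $\omega_{\bar\varphi}$ is K\"ahler uniformly in $t$. Since $\int\eta=0$, the Poincar\'e inequality yields $\|\nabla w\|_2\le C\|\eta\|_2$.

As $\rho$ is bounded, we have $\eta\in L^2(0,T;H^1)$ and $\partial_t\eta\in L^2(0,T;H^{-1})$. Thus
\[
\frac12\frac{\dd}{\dd t}\|\eta\|_2^2=-\|\nabla\eta\|_2^2+\int\nabla\eta\cdot\big(\eta\,(\beta\nabla\bar\varphi+2\nabla h)+\beta\rho\nabla w\big)\le C\|\eta\|_2^2,
\]
and Gr\"onwall's lemma gives $\eta=0$.
\end{proof}

\subsection{Entropy bounds for the particles}\label{sec:particles}

Outside $\{D_k=0\}$ the function $\Phi_k$ is smooth and $\Delta_i\Phi_k=-\theta(x_i)$. For any $\beta\ge0$ we therefore have
\[
(\Delta+\beta\nabla\Phi_k\cdot\nabla)(-\Phi_k)\le N\max\theta ,
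\]
so $-\Phi_k$ is a Lyapunov function. It follows that \eqref{eq:sde} is well posed and never reaches $\{D_k=0\}$. The same holds for the law $\bW_k$ of $N$ independent stationary Brownian motions with generator $\Delta$. The Girsanov and It\^o formulas give
\begin{equation}\label{eq:girs}
\begin{split}
\frac{\dd\bP_k}{\dd\bW_k}=\frac{\dd\pi_k}{\dd m^{\otimes N}}(x(0))\exp\Big\{&\frac\beta2\big(\Phi_k(x(T))-\Phi_k(x(0))\big)\\
&+\int_0^T\Big(\frac\beta2\sum_i\theta(x_i)-\frac{\beta^2}4|\nabla\Phi_k|^2\Big)\dd t\Big\}.
\end{split}
\end{equation}

\begin{lemma}\label{lem:apriori}
The laws of $\hat\mu^k$ under $\bP_k$ are exponentially tight. Moreover, let $\bQ_k$ be path measures with $\cH(\bQ_k|\bP_k)\le CN$, and let $f^k_t$ be their time marginals. Then
\begin{equation}\label{eq:apriori}
\int_0^T\cI(f^k_t)\,\dd t+\bE_{\bQ_k}\int_0^T|\nabla\Phi_k|^2\dd t\le C'N .
\end{equation}
\end{lemma}

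\begin{proof}
Let $\alpha=\alpha_1$. By (P1), $\int e^{-\alpha\Phi_k}\dd m(x_1)\le Ce^{-\alpha\max_{x_1}\Phi_k}$. The function $\max_{x_1}\Phi_k$ is again $\omega$-psh, or identically $-\infty$, in each of the remaining variables. Iterating, we find $\int e^{-\alpha\Phi_k}\dd m^{\otimes N}\le C^N$. By Jensen's inequality the normalizing constant of $\pi_k$ is at least $e^{-CN}$. Hence
\begin{equation}\label{eq:skoda}
\pi_k\le C^Nm^{\otimes N},\qquad\int e^{-\alpha\Phi_k}\dd\pi_k\le C^N .
\end{equation}
Since $\Phi_k\le0$, formula \eqref{eq:girs} gives
\begin{equation}\label{eq:girs2}
\log\frac{\dd\bP_k}{\dd\bW_k}+\frac{\beta^2}4\int_0^T|\nabla\Phi_k|^2\dd t\le CN-\frac\beta2\Phi_k(x(0)).
\end{equation}
By \eqref{eq:skoda}, the event $\{\Phi_k(x(0))<-RN\}$ has $\bP_k$-probability at most $e^{(C-\alpha R)N}$. On its complement, $\dd\bP_k/\dd\bW_k\le e^{C(1+R)N}$. Exponential tightness holds under $\bW_k$, by Sanov's theorem on path space, and therefore also under $\bP_k$.

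The entropy inequality and \eqref{eq:skoda} give $-\bE_{\bQ_k}\Phi_k(x(0))\le CN$. Integrating \eqref{eq:girs2} against $\bQ_k$, we obtain
\[
\cH(\bQ_k|\bW_k)+\frac{\beta^2}4\bE_{\bQ_k}\int_0^T|\nabla\Phi_k|^2\dd t\le CN .
\]
Finally, let $Y$ be a smooth time-dependent vector field on $X^N$. The operator $\Delta+\dv Y-|Y|^2$ is nonpositive, because $\int\xi^2\dv Y\le\int(|\nabla\xi|^2+\xi^2|Y|^2)$. By the Feynman--Kac formula, $\bE_{\bW_k}\exp\int_0^T(\dv Y-|Y|^2)\dd t\le1$. The entropy inequality then gives
\[
\int_0^T\!\!\int(\dv Y-|Y|^2)\,\dd f^k_t\,\dd t\le\cH(\bQ_k|\bW_k).
\]
The supremum of the left-hand side over $Y$ is $\frac14\int_0^T\cI(f_t^k)\dd t$.
\end{proof}

\section{The upper bound}\label{sec:upper}

The main task in this section is to replace the microscopic force $\nabla_i\Phi_k$ by $\nabla\varphi_\mu(x_i)$. We do this at a fixed time in Proposition \ref{prop:force}, and along trajectories in Proposition \ref{prop:dyn}. The upper bound then follows from the exponential martingale. Throughout, $k$ may run along any sequence tending to infinity.

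\begin{proposition}\label{prop:force}
Let $f_k$ be symmetric probability measures on $X^N$ with $\cI(f_k)\le CN$, under which the empirical measure converges in probability to $\mu\in\cP(X)$. Then $\cI(\mu)<\infty$, and the law of $(x_1,\nabla_1\Phi_k)$ converges weakly on $TX$ to the image of $\mu$ under $x\mapsto(x,\nabla\varphi_\mu(x))$.
\end{proposition}

\begin{proof}
\underline{Preliminary facts.} By symmetry and convexity, the first marginal of $f_k$ has Fisher information at most $\cI(f_k)/N$. Hence $\cI(\mu)<\infty$.

Fix $r\ge1$ and write $x'=(x_{r+1},\dots,x_N)$. The conditional law $f_k(\cdot|x')$ of $(x_1,\dots,x_r)$ has mean Fisher information $r\,\cI(f_k)/N\le Cr$. By \eqref{eq:sob} and H\"older's inequality, every Borel function $G\ge0$ satisfies
\begin{equation}\label{eq:holder}
\bE\,G(x_1,\dots,x_r;x')\le C_r\sup_{x'}\|G(\cdot\,;x')\|_{L^{q_r}(X^r)},\qquad q_r=1+nr .
\end{equation}

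Almost surely $D_k(x)\ne0$. Let $\psi_i\in\cK$ be $\Phi_k$ viewed as a function of its $i$-th variable, minus its maximum. Note that $\psi_i$ does not depend on $x_i$. We attach to the $i$-th particle the state
\[
z_i=(x_i,\psi_i,b_i,\zeta_i),\qquad b_i=\psi_i(x_i),\qquad\zeta_i=\nabla\psi_i(x_i)=\nabla_i\Phi_k,
\]
and we set $\Lambda_k=N^{-1}\sum_i\delta_{z_i}$.

We trivialize each fibre of $kL$ by a unit vector. Let $\ell_1,\dots,\ell_N$ be the Lagrange basis of $H^0(X,kL)$, defined by $\ell_i(x_j)=\delta_{ij}$. For $y\in X$ and $(y_1,\dots,y_N)\in X^N$ we have
\begin{equation}\label{eq:lagr}
|\ell_i(y)|^2=e^{k(\psi_i(y)-b_i)},\qquad|\det(\ell_i(y_j))|^2=e^{k(\Phi_k(y_1,\dots,y_N)-\Phi_k(x))}.
\end{equation}

\step{Step 1: the limit state.} By (P1), \eqref{eq:w11} and \eqref{eq:holder} with $r=1$,
\begin{equation}\label{eq:tight}
\bE\,b_1^2\le C,\qquad\bE\Big[1\wedge\big(|b_1-\sS_s\psi_1(x_1)|+|\zeta_1-\nabla\sS_s\psi_1(x_1)|\big)\Big]\le\eta(s),
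\end{equation}
where $\eta$ does not depend on $k$ and $\eta(s)\to0$ as $s\to0$. The maps $(x,\psi)\mapsto\sS_s\psi(x)$ and $(x,\psi)\mapsto\nabla\sS_s\psi(x)$ are continuous on the compact space $X\times\cK$. Hence the laws of $z_1$ are tight.

Along a subsequence, $\Lambda_k$ converges in law to a random probability measure $\Lambda$, whose $X$-marginal is almost surely $\mu$. By exchangeability, the law of $(z_1,\dots,z_r)$ converges to $\bE[\Lambda^{\otimes r}]$. We denote a generic state by $z=(x,\psi,b,\zeta)$.

By \eqref{eq:sob}, we have
\[
\cH\big(\law(x_1,\psi_1)\,\big|\,m\otimes\law(\psi_1)\big)\le\bE\,\Ent\big(f_k(\cdot|x_2,\dots,x_N)\big)\le C .
\]
This bound passes to the limit. So, under $\bE\Lambda$,
\begin{equation}\label{eq:ac}
\text{the conditional law of $x$ given $\psi$ is absolutely continuous.}
\end{equation}
The second bound in \eqref{eq:tight} also passes to the limit. Letting $s\to0$ and using \eqref{eq:w11} and \eqref{eq:ac}, we find that $b=\psi(x)$ and $\zeta=\nabla\psi(x)$ hold $\bE\Lambda$-almost everywhere.

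\step{Step 2: cyclical monotonicity.} We claim that almost surely, for every $r\ge2$,
\begin{equation}\label{eq:cyc}
\sum_{i=1}^r\big(\psi_i(x_{i+1})-\psi_i(x_i)\big)\le0\qquad\text{for $\Lambda^{\otimes r}$-a.e.\ }(z_1,\dots,z_r),
\end{equation}
where indices are taken modulo $r$.

For $F\in\cK_r$, let $F^\delta(x_1,\dots,x_r)$ be the maximum of $F$ over the product of the closed balls $\bar B(x_i,\delta)$. By Hartogs' and Fatou's lemmas, the map $F\mapsto\int(F^\delta-F)$ is upper semicontinuous on $\cK_r$. It decreases to $0$ as $\delta\downarrow0$, and the convergence is uniform by Dini's theorem. Moreover $0\le F^\delta-F\le-F$, and $\cK_r$ is bounded in every $L^q$ with $q<\infty$. Therefore
\[
\eta_r(\delta):=\sup_{F\in\cK_r}\|F^\delta-F\|_{L^{q_r}}\longrightarrow0\qquad\text{as }\delta\to0 .
\]

Return now to the particles, and let $F\in\cK_r$ be $\Phi_k(\cdot\,,x')$ minus its maximum. Choose points $y_j\in B(x_j,\delta)$ for $j\le r$, and consider the $r\times r$ matrix $M_{ij}=\ell_i(y_j)$. Given $S\subset\{1,\dots,r\}$, move $x_j$ to $y_j$ for $j\in S$ and leave all the other particles in place. In the determinant in \eqref{eq:lagr}, the columns of the unmoved particles are coordinate vectors. That determinant is therefore the principal minor $\det M_S$. It follows that
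\[
|\det M_S|^2\le\exp\big(k(F^\delta-F)(x_1,\dots,x_r)\big)\qquad\text{for every }S .
\]
The right-hand side is at least $1$. We apply Lemma \ref{lem:minors} to the product $M_{12}M_{23}\cdots M_{r1}$. Each $y_j$ occurs in exactly one factor, so we may optimize over these points separately and obtain
\[
\sum_{i=1}^r\Big(\sup_{B(x_{i+1},\delta)}\psi_i-b_i\Big)\le r(F^\delta-F)(x_1,\dots,x_r)+\frac{C_r}k .
\]
By \eqref{eq:holder}, the expectation of the right-hand side is at most $C_r(\eta_r(\delta)+1/k)$.

The supremum of a quasi-psh function over an open ball equals its essential supremum. Thus $(x,\psi)\mapsto\sup_{B(x,\delta)}\psi$ is lower semicontinuous on $X\times\cK$, and it dominates $\psi(x)$. Letting $k\to\infty$, we get
\[
\bE\int\Big(\sum_{i=1}^r\big(\psi_i(x_{i+1})-\psi_i(x_i)\big)\Big)^+\dd\Lambda^{\otimes r}\le C_r\eta_r(\delta).
\]
As $\delta$ is arbitrary, \eqref{eq:cyc} follows.

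\step{Step 3: a common potential.} Fix a realization of $\Lambda$. We construct an $\omega$-psh function $\Psi$ such that, for $\Lambda$-a.e.\ $z$,
\begin{equation}\label{eq:touch}
\psi-\psi(x)\le\Psi-\Psi(x)\qquad\text{on }X .
\end{equation}
Since $\mu\ll m$, the function $c(z,\tilde z)=\psi(\tilde x)-\psi(x)$ is finite $\Lambda^{\otimes2}$-almost everywhere. By \eqref{eq:cyc} and Lemma \ref{lem:rock}, there is a real measurable function $w$ such that $\chi_z:=\psi-\psi(x)+w(z)$ satisfies $\chi_z(\tilde x)\le w(\tilde z)$ for almost every $(z,\tilde z)$.

Call $z$ good if $\psi(x)$ is finite and this inequality holds for almost every $\tilde z$. Choose good states $z^1,z^2,\dots$ such that the $\chi_{z^j}$ are $L^1$-dense in $\{\chi_z:z\text{ good}\}$. The function $\sup_j\chi_{z^j}$ is finite $\mu$-almost everywhere, so it is bounded above on a set of positive $m$-measure. Since $\cK$ is bounded in $L^1$, the $\chi_{z^j}$ are uniformly bounded above on $X$.

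Let $\Psi$ be the upper semicontinuous regularization of $\sup_j\chi_{z^j}$. It is $\omega$-psh and agrees with this supremum $m$-almost everywhere, so $\Psi(\tilde x)\le w(\tilde z)$ for almost every $\tilde z$. By density, for every good $z$ the inequality $\chi_z\le\Psi$ holds almost everywhere, hence everywhere. Evaluating it at $x$ gives $w(z)\le\Psi(x)$. Thus $w(z)=\Psi(x)$ for almost every $z$, which proves \eqref{eq:touch}.

\step{Step 4: identification of $\Psi$.} Let $u,v$ be smooth $\omega$-psh functions. Define the continuous function
\[
d_u(z)=\max_X(\psi-u)+u(x)-b .
\]
By \eqref{eq:lagr}, $|\ell_i(y)|^2e^{-ku(y)}\le e^{k(d_u(z_i)-u(x_i))}$ for all $y\in X$. Expanding the determinant in \eqref{eq:lagr} over permutations, we get
\[
\cL_k(u)\le\frac{\Phi_k(x)}N+\int\big(d_u(z)-u(x)\big)\dd\Lambda_k+\frac{2\log N!}{kN}.
\]
On the other hand, $\Phi_k(x)/N\le\cL_k(v)+\int v(x)\,\dd\Lambda_k$. Since $N=O(k^n)$, we have $(\log N!)/(kN)\to0$. We combine the two inequalities and pass to the limit, using (P4) and the bound $\bE\int b^2\dd\Lambda_k\le C$. Almost surely,
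\[
\cE(v)-\int v\,\dd\mu\le\cE(u)-\int u\,\dd\mu+\int d_u\,\dd\Lambda .
\]
Both sides are continuous in $(u,v)$ for the uniform norm. By separability, the inequality holds almost surely for all $u,v$ at once.

If $u\ge\Psi$, then \eqref{eq:touch} gives $d_u(z)\le u(x)-\Psi(x)$ for almost every $z$. Taking the supremum over $v$, we obtain $E(\mu)\le\cE(u)-\int\Psi\,\dd\mu$. Letting $u$ decrease to $\Psi$ and using (P3), we conclude that $\Psi-\varphi_\mu$ is constant.

\step{Conclusion.} We have shown that, $\bE\Lambda$-almost everywhere, the function $\psi-\varphi_\mu$ attains its maximum at $x$. This function belongs to $W^{1,1}$, so its gradient vanishes $m$-almost everywhere on each of its level sets. By \eqref{eq:ac}, $\zeta=\nabla\psi(x)=\nabla\varphi_\mu(x)$ holds $\bE\Lambda$-almost everywhere. The limit law of $(x_1,\zeta_1)$ is therefore the announced one, whatever the subsequence.
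\end{proof}

For $h\in C^\infty([0,T]\times X)$, define
\[
M^h=\sum_{i=1}^N\Big[h(T,x_i(T))-h(0,x_i(0))-\int_0^T\big(\partial_th+\Delta h+\beta\nabla_i\Phi_k\cdot\nabla h\big)(t,x_i)\,\dd t\Big].
\]
Under $\bP_k$ this is the terminal value of a martingale with quadratic variation $2N\iint|\nabla h|^2\dd\hat\mu^k_t\dd t$. In particular,
\[
\mathcal M^h=\exp\Big(M^h-N\int_0^T\!\!\int|\nabla h|^2\dd\hat\mu^k_t\dd t\Big)
\]
has conditional expectation $1$ given $x(0)$.

\begin{proposition}\label{prop:dyn}
Let $\bQ_k$ be exchangeable path measures with $\cH(\bQ_k|\bP_k)\le CN$, under which $\hat\mu^k$ converges in probability to a deterministic path $\mu$. Then $\mu$ is admissible, and $N^{-1}\bE_{\bQ_k}M^h\to\ell_\mu(h)$ for every smooth $h$.
\end{proposition}

\begin{proof}
The first marginal of $f^k_t$ converges to $\mu_t$. By \eqref{eq:apriori} and Fatou's lemma, $\int_0^T\cI(\mu_t)\dd t<\infty$. For a bounded continuous function $G$ on $[0,T]\times TX$, let
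\[
e_k(t)=\bE_{\bQ_k}G\big(t,x_1(t),\nabla_1\Phi_k(x(t))\big)-\int G(t,x,\nabla\varphi_{\mu_t}(x))\,\dd\mu_t(x).
\]
For every $R$ and almost every $t$, Proposition \ref{prop:force} gives $e_k(t)\mathbf 1_{\{\cI(f_t^k)\le RN\}}\to0$. By \eqref{eq:apriori}, the set of times at which $\cI(f^k_t)>RN$ has measure at most $C/R$. Therefore $\int_0^Te_k\,\dd t\to0$.

By \eqref{eq:apriori} and exchangeability, we also have $\bE_{\bQ_k}\int_0^T|\nabla_1\Phi_k|^2\dd t\le C$. Hence $\iint|\nabla\varphi_{\mu_t}|^2\dd\mu_t\dd t\le C$, and the convergence extends to functions $G$ of linear growth. Taking $G(t,x,\zeta)=\zeta\cdot\nabla h(t,x)$ identifies the limit of the singular term in $M^h$. The other terms are bounded continuous functions of $\hat\mu^k$.
\end{proof}

\begin{proposition}\label{prop:upper}
For every path $\mu$,
\[
\lim_{\delta\to0}\limsup_{k\to\infty}\frac1N\log\bP_k\big(\hat\mu^k\in B(\mu,\delta)\big)\le-\cJ(\mu).
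\]
\end{proposition}

\begin{proof}
Call the left-hand side $-c$. We may assume that $c<\infty$. Along a subsequence there are $\delta_k\to0$ such that the conditioned laws $\bQ_k=\bP_k(\,\cdot\,|\,\hat\mu^k\in B(\mu,\delta_k))$ satisfy $N^{-1}\cH(\bQ_k|\bP_k)\to c$. Proposition \ref{prop:dyn} applies to them, so $\mu$ is admissible. By the chain rule for entropy and the entropy inequality,
\[
\cH(\bQ_k|\bP_k)\ge\cH(f_0^k|\pi_k)+\bE_{\bQ_k}\log\mathcal M^h .
\]
The static large deviation upper bound gives $\liminf N^{-1}\cH(f^k_0|\pi_k)\ge J_0(\mu_0)$. Thus
\[
c\ge J_0(\mu_0)+\ell_\mu(h)-\int_0^T\!\!\int|\nabla h|^2\dd\mu_t\dd t
\]
for all smooth $h$, and we conclude by \eqref{eq:dual}.
\end{proof}

\section{The lower bound}\label{sec:lower}

We first prove the lower bound near smooth paths, by tilting the dynamics. We then show in Proposition \ref{prop:dense} that every path of finite cost can be approximated by smooth paths with no loss in the cost.

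\begin{proposition}\label{prop:lower}
If $\bar\mu$ is smooth and $O$ is an open set of paths containing $\bar\mu$, then
\[
\liminf_{k\to\infty}\frac1N\log\bP_k(\hat\mu^k\in O)\ge-\cJ(\bar\mu).
\]
\end{proposition}

\begin{proof}
By (P2) and linear elliptic theory, $\bar\mu$ solves \eqref{eq:pde} with $u=2\nabla h$ for some smooth $h$. By \eqref{eq:dual}, $J(\bar\mu)=\iint|\nabla h|^2\dd\bar\mu_t\dd t$. The static lower bound provides $\delta_k\to0$ such that the events $A_k=\{W_2(\hat\mu^k_0,\bar\mu_0)<\delta_k\}$ satisfy $\liminf N^{-1}\log\pi_k(A_k)\ge-J_0(\bar\mu_0)$. Define
\[
\bQ_k=\frac{\mathbf 1_{A_k}}{\pi_k(A_k)}\,\mathcal M^h\,\bP_k,\qquad
\widetilde M^\xi=M^\xi-2N\int_0^T\!\!\int\nabla h\cdot\nabla\xi\,\dd\hat\mu^k_t\dd t .
\]
By Girsanov's theorem, for every smooth $\xi$ the variable $\widetilde M^\xi$ is centred under $\bQ_k$, with variance at most $C_\xi N$. Moreover, $\bQ_k$-almost surely,
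\begin{equation}\label{eq:tilt}
\log\frac{\dd\bQ_k}{\dd\bP_k}=-\log\pi_k(A_k)+\widetilde M^h+N\int_0^T\!\!\int|\nabla h|^2\dd\hat\mu^k_t\dd t .
\end{equation}
In particular $\cH(\bQ_k|\bP_k)\le CN$. By exponential tightness and the entropy inequality, the laws of $\hat\mu^k$ under $\bQ_k$ are tight.

Let $\mu$ belong to the support of a limit point of these laws. Then $\mu_0=\bar\mu_0$. Along a subsequence there are $\delta'_k\to0$ with $\bQ_k(\hat\mu^k\in B(\mu,\delta'_k))\ge N^{-1/2}$. Let $\bQ'_k$ be $\bQ_k$ conditioned on this event. The Cauchy--Schwarz inequality gives
\[
|\bE_{\bQ'_k}\widetilde M^\xi|\le C_\xi N^{3/4}.
\]
Together with \eqref{eq:tilt}, this shows that $\cH(\bQ'_k|\bP_k)\le CN$. By Proposition \ref{prop:dyn}, the path $\mu$ is admissible and $\ell_\mu(\xi)=2\iint\nabla h\cdot\nabla\xi\,\dd\mu_t\dd t$ for every $\xi$. Proposition \ref{prop:uniq} now gives $\mu=\bar\mu$.

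Hence $\hat\mu^k\to\bar\mu$ in $\bQ_k$-probability. By \eqref{eq:tilt}, $\limsup N^{-1}\cH(\bQ_k|\bP_k)\le\cJ(\bar\mu)$. The claim follows from the inequality
\[
\log\bP_k(\hat\mu^k\in O)\ge-\frac{\cH(\bQ_k|\bP_k)+\log2}{\bQ_k(\hat\mu^k\in O)} .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:dense}
If $\cJ(\mu)<\infty$, there are smooth paths $\mu^j\to\mu$ with $\limsup_j\cJ(\mu^j)\le\cJ(\mu)$.
\end{proposition}

\begin{proof}
\underline{Preliminary facts.} Let $u$ be an optimal control for $\mu$, and set
\[
w_t=\beta\nabla\varphi_{\mu_t}-\nabla\log\rho_t,\qquad v_t=w_t+u_t,\qquad\mathsf v(t)=\|v_t\|_{L^2(\mu_t)},\qquad\sigma(t)=\int_0^t\mathsf v .
\]
Then $\partial_t\mu+\dv(\mu v)=0$ and $\mathsf v\in L^2(0,T)$. By the characterization of absolutely continuous curves through the continuity equation \cite{Er10}, we have $W_2(\mu_t,\mu_{t'})\le|\sigma(t)-\sigma(t')|$.

The sets $B_K=\{t:\cI(\mu_t)>K^2\}$ are open in $[0,T]$, their measure tends to $0$, and
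\[
\int_0^\infty\!\!\int_{B_K}\mathsf v\,\dd t\,\dd K=\int_0^T\mathsf v\sqrt{\cI(\mu_t)}\,\dd t<\infty .
\]
Since $1/(K\log K)$ is not integrable at infinity, there is a sequence $K\to\infty$ along which
\begin{equation}\label{eq:pigeon}
K\log K\int_{B_K}\mathsf v\,\dd t\longrightarrow0 .
\end{equation}
From now on $K$ is a large element of this sequence. The constants below do not depend on $K$.

\step{Step 1: the heat flow with variable time.} Define
\[
s(t)=\frac1K\min_{t'\notin B_K}|\sigma(t)-\sigma(t')|,\qquad\nu_t=\sS_{s(t)}\mu_t .
\]
We have $s\le\sigma(T)/K\le s_0$, and $\nu_t=\mu_t$ outside $B_K$. We claim that
\begin{equation}\label{eq:trunc}
\cI(\nu_t)\le CK^2,\qquad W_2(\nu_t,\nu_{t'})\le C|\sigma(t)-\sigma(t')|\qquad\text{for all }t,t'.
\end{equation}
Let $t^*\notin B_K$ attain the minimum in the definition of $s(t)$. Then $\cI(\mu_{t^*})\le K^2$ and $W_2(\mu_t,\mu_{t^*})\le Ks(t)$. If $s(t)=0$, this gives $\nu_t=\mu_{t^*}$. If $s(t)>0$, we apply the last inequality in \eqref{eq:evi}. In both cases the first bound follows.

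For the second bound, suppose that $s(t)\le s(t')$. By \eqref{eq:evi},
\[
\begin{split}
W_2(\nu_t,\nu_{t'})&\le W_2\big(\nu_t,\sS_{s(t')-s(t)}\nu_t\big)+W_2\big(\sS_{s(t')}\mu_t,\sS_{s(t')}\mu_{t'}\big)\\
&\le CK\,(s(t')-s(t))+C|\sigma(t)-\sigma(t')| .
\end{split}
\]
Since $K(s(t')-s(t))\le|\sigma(t)-\sigma(t')|$, this proves \eqref{eq:trunc}.

Thus $\nu$ solves a continuity equation with a velocity field $v'$ satisfying $\|v'_t\|_{L^2(\nu_t)}\le C\mathsf v(t)$. For smooth $\xi$, the absolutely continuous function $t\mapsto\int\xi\,\dd(\nu_t-\mu_t)$ vanishes outside $B_K$, and so does its derivative almost everywhere. We may therefore take $v'=v$ outside $B_K$.

Let $w'$ be defined from $\nu$ as $w$ was from $\mu$. Then $w'=w$ outside $B_K$. By Lemma \ref{lem:drift}(b) and \eqref{eq:trunc},
\begin{equation}\label{eq:wprime}
\|w'_t\|^2_{L^2(\nu_t)}\le CK^2\log^2K\qquad\text{for all }t .
\end{equation}

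\step{Step 2: the time change.} Define
\[
a(t)=\begin{cases}c_K&\text{if }t\notin B_K,\\[2pt]
c_K\Big(\dfrac{\mathsf v(t)}{K\log K}+K^{-3}\Big)&\text{if }t\in B_K,\end{cases}
\]
where $c_K$ is chosen so that $\int_0^Ta=T$. Then $c_K\to1$. The map $\tau(t)=\int_0^ta$ is a homeomorphism of $[0,T]$, absolutely continuous together with its inverse, and it tends uniformly to the identity. Define the path $\mu^K$ by $\mu^K_{\tau(t)}=\nu_t$. Then $\mu^K\to\mu$ uniformly, and $\mu^K$ is admissible by \eqref{eq:trunc} and Lemma \ref{lem:drift}(b).

The path $\mu^K$ solves \eqref{eq:pde} with the control equal to $v'_t/a(t)-w'_t$ at time $\tau(t)$. Using \eqref{eq:wprime}, we obtain
\[
\begin{split}
4J(\mu^K)&\le\int_0^T\|v'_t/a-w'_t\|^2_{L^2(\nu_t)}\,a\,\dd t\\
&\le c_K\int_0^T\|v_t/c_K-w_t\|^2_{L^2(\mu_t)}\dd t+C\int_{B_K}\Big(\frac{\mathsf v^2}{a}+aK^2\log^2K\Big)\dd t\\
&\le4J(\mu)+o(1)+CK\log K\int_{B_K}\mathsf v\,\dd t+\frac{C\log^2K}{K}.
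\end{split}
\]
By \eqref{eq:pigeon}, $\limsup J(\mu^K)\le J(\mu)$.

The initial point is $\mu_0^K=\sS_{s(0)}\mu_0$, with $s(0)\to0$. The entropy decreases along the heat flow, so (P3) gives $\limsup J_0(\mu^K_0)\le J_0(\mu_0)$. By a diagonal argument, it remains to treat paths with $\sup_t\cI(\mu_t)<\infty$.

\step{Step 3: mollification.} Assume that $\sup_t\cI(\mu_t)<\infty$, and let $j=\rho v$. Outside $[0,T]$, extend $\rho$ by its endpoint values and $j$ by zero. Let $R_\eps$ be the space-time mollifier of Lemma \ref{lem:moll}, and set $\rho^\eps=R_\eps\rho$ and $j^\eps=R_\eps j$. The path $\mu^\eps=\rho^\eps m$ is smooth and converges uniformly to $\mu$. By convexity and \eqref{eq:evi}, $\cI(\mu_t^\eps)$ is bounded uniformly in $t$ and $\eps$. In particular $J_0(\mu_0^\eps)\to J_0(\mu_0)$.

Since $\partial_t\rho^\eps+\dv j^\eps=0$, the path $\mu^\eps$ solves \eqref{eq:pde} with the control $u^\eps$ given by
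\[
\sqrt{\rho^\eps}\,u^\eps=\frac{j^\eps+\nabla\rho^\eps}{\sqrt{\rho^\eps}}-\beta\sqrt{\rho^\eps}\,\nabla\varphi_{\mu^\eps_t}.
\]
The first term converges in $L^2([0,T]\times X)$ by Lemma \ref{lem:moll}. The second converges by Lemma \ref{lem:drift}(b),(c) and dominated convergence in time. Thus $\sqrt{\rho^\eps}u^\eps\to\sqrt\rho\,u$ in $L^2$, and $\limsup J(\mu^\eps)\le J(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:upper}, \ref{prop:lower} and \ref{prop:dense}, for every path $\mu$ we have
\[
\lim_{\delta\to0}\liminf_{k\to\infty}\frac1N\log\bP_k\big(\hat\mu^k\in B(\mu,\delta)\big)=\lim_{\delta\to0}\limsup_{k\to\infty}\frac1N\log\bP_k\big(\hat\mu^k\in B(\mu,\delta)\big)=-\cJ(\mu).
\]
This implies that $\cJ$ is lower semicontinuous and that the weak LDP holds \cite[Theorem 4.1.11]{DZ98}. Exponential tightness, proved in Lemma \ref{lem:apriori}, gives the full LDP and the compactness of the sublevel sets \cite[Lemma 1.2.18]{DZ98}.
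\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dg}]
Take $\beta_0=\beta$ and $U=0$. By \eqref{eq:girs}, the measure $\bP_k$ is invariant under time reversal. Writing $\check\mu_t=\mu_{T-t}$, uniqueness of rate functions gives
\[
\cF(\mu_0)+J(\mu)=\cF(\mu_T)+J(\check\mu).
\]
Absolute continuity of $\mu$ was shown at the beginning of the proof of Proposition \ref{prop:dense}. Let $v$ be the velocity field of minimal norm, so that $\|v_t\|_{L^2(\mu_t)}=|\dot\mu_t|$.

The field $w_t=\beta\nabla\varphi_{\mu_t}-\nabla\log\rho_t$ lies in the closure of smooth gradients in $L^2(\mu_t)$. For the first term this follows from \eqref{eq:hardy}, and for the second see \cite{Er10}. Hence
\[
4J(\mu)=\int_0^T\|v_t-w_t\|^2_{L^2(\mu_t)}\dd t,\qquad4J(\check\mu)=\int_0^T\|v_t+w_t\|^2_{L^2(\mu_t)}\dd t .
\]
The parallelogram identity gives $J(\mu)+J(\check\mu)$, the first display gives $J(\mu)-J(\check\mu)$, and the formula follows.
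\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lln}]
Take $\beta_0=0$ and $U=-\log\bar\rho_0$. A zero of $\cJ$ is an admissible solution of \eqref{eq:pde} with $u=0$ and initial point $\bar\mu_0$. By Proposition \ref{prop:uniq} it equals $\bar\mu$. Since $\cJ$ has compact sublevel sets, its infimum outside $B(\bar\mu,\delta)$ is positive, and the upper bound applies.
\end{proof}

\appendix
\section{Appendix}\label{sec:app}

The first lemma is a quantitative form of a theorem of Lin and Sturmfels \cite{LS09}, according to which cycle products are integral over the ring generated by the principal minors. We include a direct proof.

\begin{lemma}\label{lem:minors}
For every $r$ there is $C_r$ with the following property. If all the principal minors of a complex $r\times r$ matrix $M$ have modulus at most $K\ge1$, then $|M_{12}M_{23}\cdots M_{r1}|\le(C_rK)^r$.
\end{lemma}

\begin{proof}
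Let $\lambda(M)$ be the largest geometric mean of the $|M_{ij}|$ along a directed cycle, loops included. Let $\gamma(M)=\max_{S\neq\emptyset}|\det M_S|^{1/|S|}$. Since $\gamma(M)\le K$, it suffices to show that $\lambda\le C_r\gamma$. Both functions are homogeneous of degree one, so we may assume that $\lambda(M)=1$.

Let $d_j\ge1$ be the largest modulus of a product of entries along a directed path ending at $j$, the empty path included. It is finite because every cycle product has modulus at most $1$, and it satisfies $d_i|M_{ij}|\le d_j$. Replacing $M_{ij}$ by $d_iM_{ij}/d_j$ changes neither the principal minors nor the cycle products. We may thus assume that $M$ lies in the compact set $\{|M_{ij}|\le1,\ \lambda(M)=1\}$.

It remains to see that the continuous function $\gamma$ does not vanish on this set. Take a shortest directed cycle of nonzero entries, and let $S$ be its vertex set. Any other nonzero entry of $M_S$ would produce a shorter cycle. Hence $\det M_S$ is, up to sign, the product of the entries of the cycle, which is nonzero.
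\end{proof}

The second lemma is Rockafellar's construction \cite{Ro66}, with essential suprema in place of suprema.

\begin{lemma}\label{lem:rock}
Let $(Z,\Lambda)$ be a probability space and let $c$ be a measurable function on $Z^2$ that is finite almost everywhere. Suppose that, for every $r\ge2$,
\[
c(z_1,z_2)+\dots+c(z_{r-1},z_r)+c(z_r,z_1)\le0\qquad\Lambda^{\otimes r}\text{-almost everywhere}.
\]
Then there is a measurable function $w:Z\to\mathbb R$ such that $w(z)+c(z,\tilde z)\le w(\tilde z)$ for almost every $(z,\tilde z)$.
\end{lemma}

\begin{proof}
By Fubini's theorem, we can choose $z_0$ such that $c(z_0,\cdot)$ and $c(\cdot,z_0)$ are finite almost everywhere, and such that the cycle inequality holds for almost every cycle of each length starting at $z_0$. Set $w_0(z)=c(z_0,z)$ and
\[
w_r(z)=\esssup_{z_1,\dots,z_r}\big\{c(z_0,z_1)+\dots+c(z_r,z)\big\},\qquad w=\sup_{r\ge0}w_r .
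\]
Then $c(z_0,z)\le w(z)\le-c(z,z_0)$ almost everywhere, so $w$ is real valued after a modification on a null set. By Fubini's theorem again, $w_r(z)+c(z,\tilde z)\le w_{r+1}(\tilde z)$ for almost every $(z,\tilde z)$. Taking the supremum over $r$ concludes the proof.
\end{proof}

\end{document}
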